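# The Drury–Christ conjecture for the X-ray and k-plane transforms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kakeya maximal estimate in $\mathbb R^{n-k+1}$ implies the full conjectured range of global, scale-invariant mixed-norm estimates for the $k$-plane transform in $\mathbb R^n$, with no loss in any exponent. Combined with the 2026 proof of the Kakeya maximal conjecture, this settles the Drury–Christ conjecture for all $n$ and $k$. It includes the conjectured Strichartz estimates for kinetic transport. Independently of that input, we extend Christ's 1984 range of exponents, prove the Ellenberg–Oberlin–Tao $k$-plane maximal conjecture over finite fields, and prove the Germain–Latocca conjecture on tori.

## 1. Introduction

Let $1\le k<n$ and $d=n-k$. Let $G=G(n,k)$ be the Grassmannian with its invariant probability measure, and let $B$ be the closed unit ball of $\mathbb R^n$. The $k$-plane transform is
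$$Tf(\pi,y)=T_{n,k}f(\pi,y)=\int_{y+\pi}f,\qquad \pi\in G,\ y\in\pi^\perp .$$
For $k=1$ it is the X-ray transform. The inequality
$$\|Tf\|_{L^q(L^r)}:=\Big(\int_G\|Tf(\pi,\cdot)\|_{L^r(\pi^\perp)}^q\,d\pi\Big)^{1/q}\le C\|f\|_{L^p(\mathbb R^n)}\tag{1.1}$$
can hold only if
$$1\le p<\frac nk,\qquad \frac np-\frac dr=k,\qquad q\le dp'.\tag{1.2}$$
The **Drury–Christ conjecture** [C1] asserts that these conditions are sufficient.

### Previous results

Oberlin and Stein [OS] proved the conjecture for $k=n-1$. Building on work of Drury [D1, D2], Christ [C1] proved it for $k\ge n/2$, and for every $k$ when
$$p\le \frac{n+1}{k+1}.$$
For $k<n/2$ this has remained the best known range; see [GL, §2] and [Te] for recent accounts.

Beyond it, Wolff [Wo], Łaba–Tao [LT] and R. Oberlin [Ob2] proved X-ray estimates for functions supported in a ball, with a loss of derivatives or of exponents. The corresponding local estimates for $k\ge2$ [Ob1, Ob2] miss the conjectured $q$ by a definite amount.

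Let $f_\delta^*(\theta)$ be the supremum of the averages of $|f|$ over unit tubes of radius $\delta$ and direction $\theta$. The Kakeya maximal conjecture in $\mathbb R^m$ is the statement
$$\mathrm K(m):\qquad \|f^*_\delta\|_{L^m(S^{m-1})}\le C_\varepsilon\delta^{-\varepsilon}\|f\|_{L^m(\mathbb R^m)}\quad\text{for every }\varepsilon>0 .$$
After Wang and Zahl [WZ] proved the Kakeya set conjecture in $\mathbb R^3$, OpenAI released a proof of $\mathrm K(3)$ [OA1]. It then released a proof of Sogge's local smoothing conjecture in every dimension [OA2]; see [Wa] for an exposition. Local smoothing implies $\mathrm K(m)$ through the Bochner–Riesz and restriction conjectures [So, Ta, Bo].

Two obstacles separate Kakeya estimates from (1.1). First, interpolation gives only local estimates off the critical exponents, whereas the critical inequality is invariant under the whole affine group. Second, iterating an estimate for lines does not give the sharp $q$ for planes. The second obstacle is present even over finite fields [EOT, EE].

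### New results

**Theorem 1.** *If $\mathrm K(n-k+1)$ holds, then (1.1) holds for all exponents satisfying (1.2).*

For $k=1$ the converse is classical, so the Drury–Christ and Kakeya maximal conjectures are equivalent. Combining Theorem 1 with [OA2] gives the following.

**Corollary 2.** *The Drury–Christ conjecture holds for all $1\le k<n$.*

For the X-ray transform in $\mathbb R^3$, [OA1] suffices. The manuscripts [OA1, OA2] are recent preprints, which we use as black boxes. Corollary 2 is the only statement in this paper that depends on them.

Theorem 1 comes from two transfer principles. Parametrize the critical exponents, those with $q=dp'$, by
$$(p_\beta,q_\beta,r_\beta)=\Big(\frac{n+\beta}{k+\beta},\ n+\beta,\ \frac{n+\beta}{\beta}\Big).$$
For $\beta\ge0$, let $\mathrm{DC}_\beta(n,k)$ be the statement that (1.1) holds at $(p_{\beta'},q_{\beta'},r_{\beta'})$ for every $\beta'>\beta$. Christ's theorem gives $\mathrm{DC}_1$. The conjecture is $\mathrm{DC}_0$, since smaller $q$ follow from Hölder's inequality and $p=1$ follows from Fubini's theorem.

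**Theorem 3.** *Let $\beta\ge0$.*

1. *Suppose $(1/p_\beta,1/q_\beta,1/r_\beta)$ is a limit of triples $(1/p,1/q,1/r)$ for which (1.1) holds for functions supported in $B$. Then $\mathrm{DC}_\beta(n,k)$ holds.*
2. *If $k\ge2$, then $\mathrm{DC}_\beta(n-1,k-1)$ implies $\mathrm{DC}_\beta(n,k)$.*
3. *The Drury–Christ conjecture holds for $p<\frac{4n+3}{4k+3}$ when $n-k\ge5$, and for $p<\frac52$ when $(n,k)=(3,1)$.*

Write $\rho(t,x)=\int_{\mathbb R^d} f_0(x-tv,v)\,dv$ for the density of a solution of the free Liouville equation. Let $\mathcal M_\delta f(\pi)$ be the supremum of the averages of $|f|$ over $\delta$-neighbourhoods of unit $k$-discs parallel to $\pi$. Let $\mathcal Nf(\pi)=\sup_y|Tf(\pi,y)|$.

**Corollary 4.** *Assume $\mathrm K(d+1)$.*

1. *If $p>\frac{d+1}d$, $a'=dp$ and $b=\frac{dp}{d+1}$, then $\|\rho\|_{L^p(\mathbb R\times\mathbb R^d)}\le C\|f_0\|_{L^a_vL^b_x}$.*
2. *If $1\le p<n/k$ and $q\le dp'$, then $\|\mathcal M_\delta f\|_{L^q(G)}\le C\delta^{k-n/p}\|f\|_p$.*
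3. *If $k\ge2$, $p>n/k$ and $q<kp$, then $\|\mathcal Nf\|_{L^q(G)}\le C\|f\|_p$ for continuous $f$ supported in $B$.*

Part 1 is Conjecture 1 of [GL], and part 2 is Conjecture 1.2 of [Ob1]. Part 3 is Conjecture 1.1 of [Ob1] except for the endpoint $q=kp$, which we do not obtain.

Our method also proves the critical estimate in Conjecture 4.13 of [EOT]. Partial results appear in [Bu, EOT].

**Theorem 5.** *Let $\mathbb F$ be a finite field and $G$ the set of $k$-dimensional subspaces of $\mathbb F^n$. For all $f:\mathbb F^n\to\mathbb C$,*
$$\Big(\frac1{|G|}\sum_{\pi\in G}\Big(\max_{x}\sum_{u\in x+\pi}|f(u)|\Big)^n\Big)^{1/n}\le C_n\|f\|_{\ell^{n/k}(\mathbb F^n)} .$$

Finally, a separate short argument proves the conjecture of Germain and Latocca on tori.

**Theorem 6.** *Let $d\ge2$, $2<p<\infty$, $p'<a\le p$, $b\ge\frac{dp}{d+1}$ and $\gamma=\frac d{a'}-\frac1p$. If $f_0$ on $\mathbb T^d\times\mathbb R^d$ has mean zero in $x$, then*
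$$\|\rho\|_{L^p(\mathbb R\times\mathbb T^d)}\le C\||v|^\gamma f_0\|_{L^a_vL^b_x}.$$

For finite $p$ these conditions are necessary [GL]. Sufficiency was proved there when $a<\min\{2,\frac{dp}{dp-d-1}\}$, and when $a<p$ and $b>\frac{dp}{d+1}$.

### Method

We rewrite (1.1) as an entropy inequality $\Delta\le\beta I+C$ for a random point and a random subspace. The main step, Proposition 4.1, is an inverse theorem. If Christ's inequality $\Delta\le I+C$ is within $R$ of equality, then the point can be confined to ellipsoids whose volume exceeds its effective volume by a factor $e^{O(R)}$, on logarithmic average. This confinement costs only $O(\log(1+R))$ in the inequality. An $\varepsilon$-loss in a local estimate then becomes a loss $O(\varepsilon R)$, which is absorbed by increasing $\beta$.

The entropy duality follows Carlen and Cordero-Erausquin [CC]. Section 3 is an entropic form of Drury's argument. The random walk in Section 4 is inspired by Christ's work on quasiextremals [C2]. The rounding there is motivated by the finite Assouad–Nagata dimension of Lie groups [HP]. Slicing planes by lines, and the use of $L^2$ smoothing, go back to Bourgain [Bo].

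## 2. The entropy formulation

In Sections 2–6, $C$ denotes a constant depending only on $n$ and on fixed exponents. Dependence on $\varepsilon$ is always indicated.

We write $h$ for differential entropy, $H$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information. Besides the chain rule and data processing, we use three standard facts.

- **(E1)** Gibbs' inequality: if $V$ has finite entropy and $\Xi\ge0$, then $h(V)+\mathbb E\log\Xi(V)\le\log\int\Xi$.
- **(E2)** If $S$ is a random positive integer, then $H(S)\le1+\log\mathbb ES$.
- **(E3)** If $Z$ is discrete, then $H(Z)\le I(V;V')+H(Z|V)+H(Z|V')$.

Fact (E3) follows from $H(Z)=I(Z;V')+H(Z|V')$ and $I(Z;V')\le I(V;V')+H(Z|V)$.

A random pair $(X,\pi)\in\mathbb R^n\times G$ is *admissible* if it has a bounded, compactly supported density. Admissibility is preserved by invertible affine maps and by conditioning on events of positive probability.

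Put $P=X+\pi$. Affine planes carry the measure $dP=dy\,d\pi$, and each plane carries its Lebesgue measure $\lambda_P$, so that $dx\,d\pi=d\lambda_P\,dP$. The densities of $X$, $\pi$ and $P$ are bounded and compactly supported. Their entropies are therefore finite, and
$$h(X,\pi)=h(X|P)+h(P|\pi)+h(\pi).\tag{2.1}$$

**Lemma 2.1.** *Let $1<p,q<\infty$, $1<r\le\infty$, and let $\Omega$ be $B$ or $\mathbb R^n$. Then (1.1) holds with constant $A$ for functions supported in $\Omega$ if and only if*
$$h(X|P)+\tfrac1r h(P|\pi)+\tfrac1q h(\pi)-\tfrac1p h(X)\le\log A\tag{2.2}$$
*for all admissible pairs with $X\in\Omega$.*

*Proof.* Assume (1.1). Let $f_X,f_\pi,f_{P|\pi}$ denote the densities, and put
$$u=f_X^{1/p},\qquad w=f_{P|\pi}^{1/r'}f_\pi^{1/q'}.$$
Then $\|u\|_p=\|w\|_{L^{q'}(L^{r'})}=1$. Apply (E1) to $(X,\pi)$ with $\Xi(x,\pi)=u(x)w(x+\pi)$, whose integral is $\langle Tu,w\rangle\le A$. By (2.1), the result is (2.2).

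Conversely, let $u,w\ge0$ be bounded and compactly supported, with these norms equal to $1$ and $u$ supported in $\Omega$. Suppose $\langle Tu,w\rangle>0$, and give $(X,\pi)$ the density $u(x)w(x+\pi)/\langle Tu,w\rangle$. Then
$$\log\langle Tu,w\rangle=h(X,\pi)+\mathbb E\log u(X)+\mathbb E\log w(P).$$
By (E1), $\mathbb E\log u(X)\le-h(X)/p$. Applying (E1) conditionally on $\pi$, and then to $\pi$, gives
$$\mathbb E\log w(P)\le-\tfrac1{r'}h(P|\pi)+\mathbb E\log\|w(\pi,\cdot)\|_{r'}\le-\tfrac1{r'}h(P|\pi)-\tfrac1{q'}h(\pi).$$
So (2.2) gives $\langle Tu,w\rangle\le A$, and (1.1) follows by duality. ∎

Define
$$\Delta=n\,h(X|P)+h(\pi)-k\,h(X),\qquad I=I(X;\pi)=h(X)-h(X|P)-h(P|\pi).$$
At the exponents $(p_\beta,q_\beta,r_\beta)$, the left side of (2.2) equals $(\Delta-\beta I)/(n+\beta)$. Thus (1.1) at these exponents is equivalent to
$$\Delta\le\beta I+C\quad\text{for all admissible pairs.}\tag{2.3}$$

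**Lemma 2.2.** *$\Delta$ and $I$ are invariant under invertible affine maps.*

*Proof.* This is clear for $I$ and for translations. Let $g$ be linear, and let $J(\pi)$ be the Jacobian of $g|_\pi$. Then $h(X)$ increases by $\log|\det g|$, and $h(X|P)$ increases by $\mathbb E\log J(\pi)$.

The tangent space of $G$ at $\pi$ is $\operatorname{Hom}(\pi,\mathbb R^n/\pi)$. Hence $\pi\mapsto g\pi$ has Jacobian $(|\det g|/J)^kJ^{-d}=|\det g|^kJ^{-n}$, and $h(\pi)$ increases by $k\log|\det g|-n\mathbb E\log J(\pi)$. The three changes cancel in $\Delta$. ∎

## 3. The deficit in Christ's inequality

Write $[y_0,\dots,y_m]$ for $m!$ times the $m$-dimensional volume of the simplex with these vertices. The next lemma is a case of the known determinant inequalities [C1, D2, Gr]. We include a proof.

**Lemma 3.1.** *Let $\alpha_0,\dots,\alpha_m\in(0,1/m)$ have sum $1$. For every probability density $\phi$ on $\mathbb R^m$,*
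$$\int[y_0,\dots,y_m]^{-1/2}\prod_{i=0}^m\phi(y_i)^{1-\alpha_i/2}\,dy\le C_{m,\alpha}.$$

*Proof.* Consider the integral of $[y]^{-1/2}$ over a product $E_0\times\dots\times E_m$ of sets of finite measure. Fix $y_l$ and translate it to the origin. By Steiner symmetrization and the rearrangement inequality of [BLL], the integral over the other variables is at most its value for centred balls of the same measures. By homogeneity, that value is $C\prod_{i\ne l}|E_i|^{1-1/(2m)}$.

Integrating in $y_l$ and taking geometric means over $l$ gives
$$\int_{E_0\times\dots\times E_m}[y]^{-1/2}dy\le C\prod_i|E_i|^{1-\alpha_i'/2}$$
for every $\alpha'\in[0,1/m]^{m+1}$ with sum $1$.

Now let $F_j=\{2^j\le\phi<2^{j+1}\}$ and $w_j=2^j|F_j|$, so that $\sum w_j\le1$. The contribution of $F_{j_0}\times\dots\times F_{j_m}$ is at most
$$C\,2^{\sum_i j_i(\alpha_i'-\alpha_i)/2}\prod_iw_{j_i}^{1-\alpha_i'/2}.$$
Obtain $\alpha'$ from $\alpha$ by moving a small fixed mass from an index with largest $j_i$ to one with smallest $j_i$. The contribution is then at most $C2^{-c(\max j_i-\min j_i)}\sum_iw_{j_i}$ with $c>0$, which is summable. ∎

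Fix an admissible pair. Let $\phi_P$ be the conditional density of $X$ on $P$. Given $P$, let $X_0,\dots,X_{k+1}$ be independent with density $\phi_P$. Put
$$\tau=(k+1)h(X)-h(X_0,\dots,X_k),\qquad U=\mathbb E\log[X_0,\dots,X_k]-h(X|P).$$
Subadditivity of entropy gives $0\le I(X_0;X_1)\le\tau$.

**Lemma 3.2.** *There is a constant $C_0$ such that $R:=I-\Delta+C_0\ge1$ and*
$$\tau\le CR,\qquad -C\le U\le CR.\tag{3.1}$$
*Moreover, the barycentric coordinates $s^0,\dots,s^k$ of $X_{k+1}$ with respect to $X_0,\dots,X_k$ satisfy*
$$\mathbb E\big|\log|s^j|\big|\le CR.\tag{3.2}$$

*Proof.* For $\alpha$ as in Lemma 3.1 with $m=k$, set
$$\xi_\alpha=\log[X_0,\dots,X_k]+\sum_i\alpha_i\log\phi_P(X_i).$$
That lemma, applied on each plane, gives $\mathbb Ee^{-\xi_\alpha/2}\le C$. So the negative part of $\xi_\alpha$ has bounded mean. Since $\mathbb E\xi_\alpha=U$,
$$U\ge-C,\qquad \mathbb E|\xi_\alpha|\le U+C.\tag{3.3}$$
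Also $U<\infty$, by compactness of the support.

The Blaschke–Petkantschin formula [SW, §7.2] states that
$$dx_0\cdots dx_k=c\,[x_0,\dots,x_k]^d\,d\lambda_P(x_0)\cdots d\lambda_P(x_k)\,dP .$$
Therefore
$$h(X_0,\dots,X_k)=h(P)+(k+1)h(X|P)+d\big(h(X|P)+U\big)+\log c .$$
Since $h(P)+h(X|P)=h(X)+h(\pi)-I$, this rearranges to
$$I-\Delta=\tau+dU+\log c .$$
Together with $\tau\ge0$ and (3.3), this proves (3.1) for a suitable $C_0$. It also gives $\mathbb E|\xi_\alpha|\le CR$.

Let $\alpha$ be the uniform vector. Let $\tilde\alpha$ be obtained from it by moving a small fixed mass from index $1$ to index $0$. Considering $\xi_{\tilde\alpha}-\xi_\alpha$ yields
$$\mathbb E|\log\phi_P(X_0)-\log\phi_P(X_1)|\le CR.$$
Let $\xi_\alpha^{(j)}$ be $\xi_\alpha$ with $X_j$ replaced by $X_{k+1}$. By Cramer's rule,
$$\log|s^j|=\xi_\alpha^{(j)}-\xi_\alpha+\frac{\log\phi_P(X_j)-\log\phi_P(X_{k+1})}{k+1}.$$
Exchangeability now gives (3.2). ∎

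The bound $R\ge1$ is (2.3) with $\beta=1$, which is Christ's theorem.

## 4. Localization to ellipsoids

**Proposition 4.1.** *Let $(X,\pi)$ be admissible and $R=I-\Delta+C_0$. On an extension of the probability space there is a random ellipsoid $Z$, taking countably many values, such that $X\in Z$ almost surely and*
$$H(Z)\le CR,\qquad \mathbb E\log|Z|\le h(X)+CR,\tag{4.1}$$
$$I(\pi;Z|X)+I(X;Z|P)\le C\log(1+R).\tag{4.2}$$

*Proof.* Let $f$ be the density of $X$, and let $N=2n+1$.

**Step 1: a random walk.** Form the stationary Markov chain
$$W_0,\ P_1,\ W_1,\ \dots,\ P_N,\ W_N .$$
Here $W_0$ has density $f$, the plane $P_i$ is drawn from the law of $P$ given $X=W_{i-1}$, and $W_i$ is drawn from $\phi_{P_i}$. We identify $(X,P)$ with $(W_n,P_{n+1})$. Put
$$V=(W_0,\dots,W_n),\qquad V'=(W_{n+1},\dots,W_N).$$
Let $\Sigma$ and $\Sigma'$ be the simplices with these vertices, and let $\mathcal H$ be the convex hull of $\Sigma\cup\Sigma'$. The Markov property and (3.1) give
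$$I(\pi;V|X)=0,\qquad I(X;V'|P)=0,\qquad I(V;V')=I(X_0;X_1)\le CR.\tag{4.3}$$

**Step 2: the simplices are large.** We have
$$h(V)=(n+1)h(X)-nI(X_0;X_1)\ge(n+1)h(X)-CR.$$
Apply (E1) to $V$, taking for $\Xi$ the integrand of Lemma 3.1 with $m=n$, $\phi=f$ and uniform $\alpha$. This gives
$$h(V)-(n+\tfrac12)h(X)-\tfrac12\mathbb E\log[W_0,\dots,W_n]\le C.$$
By stationarity, therefore,
$$\mathbb E\log|\Sigma|=\mathbb E\log|\Sigma'|\ge h(X)-CR.\tag{4.4}$$

**Step 3: the convex hull is small.** We claim that
$$\mathbb E\log|\mathcal H|\le h(X)+CR.\tag{4.5}$$
Given the chain, draw further independent points $Y_i^1,\dots,Y_i^k$ from $\phi_{P_i}$ for each $i$. Write
$$W_i=W_{i-1}+\sum_{j=1}^ks_i^ju_i^j,\qquad u_i^j=Y_i^j-W_{i-1},\qquad s_i^0=1-\sum_{j=1}^ks_i^j.\tag{4.6}$$
By (3.2), $\mathbb E|\log|s_i^j||\le CR$ for $0\le j\le k$. Let $Y=(Y_i^j)$ and $s=(s_i^j)$, both indexed by $1\le i\le N$ and $1\le j\le k$.

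We compute $h(W_0,Y,s)$ by revealing $W_0,Y_1,s_1,Y_2,s_2,\dots$ in order. The conditional entropy of $Y_i$ is $h(X_1,\dots,X_k|X_0)=kh(X)-\tau$. The points $W_{i-1},Y_i^1,\dots,Y_i^k$ determine $P_i$. By a linear change of variables on $P_i$, the conditional entropy of $s_i$ is $-U$. Hence
$$h(W_0,Y,s)=(1+Nk)h(X)-N(\tau+U)\ge(1+Nk)h(X)-CR.\tag{4.7}$$

By (4.6), $W_N=w_N(W_0,Y,s)$, where $w_N$ is a polynomial map of degree at most $N$ in $s$. For a set $\iota$ of $n$ of the indices $(i,j)$, let $J_\iota=\det(\partial w_N/\partial s_\iota)$. Define
$$\Xi(w_0,y,s)=f(w_0)\Big(\prod_{i,j}f(y_i^j)\Big)f(w_N)\sum_\iota|J_\iota|\prod_{(i,j)\notin\iota}(1+|s_i^j|)^{-2}.$$
By Bézout's theorem, a point has at most $N^n$ nondegenerate preimages under $s_\iota\mapsto w_N$. The area formula gives $\int f(w_N)|J_\iota|\,ds_\iota\le N^n$, so $\int\Xi\le C$.

Each of $W_0$, $Y_i^j$ and $W_N$ has density $f$. Thus (E1), (4.7) and the logarithmic moment bounds on $s$ give
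$$\mathbb E\log\max_\iota|J_\iota|\le h(X)+CR .$$

From (4.6) we have $\partial w_N/\partial s_i^j=s_{i+1}^0\cdots s_N^0\,u_i^j$. Let $M=\max_\iota|\det(u_i^j)_{(i,j)\in\iota}|$. Then
$$\log M\le\log\max_\iota|J_\iota|+n\sum_i\big|\log|s_i^0|\big|,$$
so $\mathbb E\log M\le h(X)+CR$.

Finally, let $\sigma=\max_{i,j}|s_i^j|$. Every $W_i$ lies in the zonotope
$$W_0+\Big\{\sum_{i,j} t_i^ju_i^j:\ |t_i^j|\le\sigma\Big\}.$$
Its volume is $(2\sigma)^n\sum_\iota|\det(u_i^j)_{(i,j)\in\iota}|\le C\sigma^nM$. Since $\mathbb E\log\sigma\le CR$, this proves (4.5).

**Step 4: the two simplices are comparable.** Consider affine maps $x\mapsto b+Lx$ with $L$ lower triangular with positive diagonal. Identify them with the lower triangular matrices $\begin{pmatrix}1&0\\ b&L\end{pmatrix}$, indexed by $0,\dots,n$. Every ellipsoid is the image of $B$ under a unique such map.

Let $g(B)$ and $g'(B)$ be the minimal-volume ellipsoids containing $\Sigma$ and $\Sigma'$. By John's theorem, $g(B/n)\subset\Sigma\subset g(B)$, and likewise for $g'$.

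The convex set $g^{-1}\mathcal H$ contains $B/n$ and has volume at most $C|\mathcal H|/|\Sigma|$. It therefore lies in the centred ball of radius $C|\mathcal H|/|\Sigma|$. It also contains $g^{-1}g'(B/n)$. Hence $\|g^{-1}g'\|\le C|\mathcal H|/|\Sigma|$, and symmetrically $\|g'^{-1}g\|\le C|\mathcal H|/|\Sigma'|$.

Let $S$ be the least positive integer such that
$$\|g^{-1}g'\|\le 2^S,\qquad\|g'^{-1}g\|\le2^S.\tag{4.8}$$
The variables $\log(|\mathcal H|/|\Sigma|)$ and $\log(|\mathcal H|/|\Sigma'|)$ are nonnegative, so (4.4) and (4.5) give $\mathbb ES\le CR$. By (E2), $H(S)\le C\log(1+R)$.

**Step 5: rounding.** Write $g=\nu\Lambda$, with $\nu$ lower unipotent and $\Lambda$ diagonal. Define a diagonal matrix $\hat\Lambda$ by
$$\hat\Lambda_i=2^{\lceil\log_2\Lambda_i\rceil}\,4^{iS},\qquad 0\le i\le n.$$
Note that $\hat\Lambda_0=\Lambda_0=1$. Integer row operations give a unique factorization
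$$\hat\Lambda^{-1}\nu\hat\Lambda=\Gamma\omega,$$
where $\Gamma$ and $\omega$ are lower unipotent, $\Gamma$ has integer entries, and the entries of $\omega$ below the diagonal lie in $[0,1)$.

Then $g=\hat\Lambda\Gamma\cdot\omega\hat\Lambda^{-1}\Lambda$. The factor $\omega\hat\Lambda^{-1}\Lambda$ maps $B$ into $C_1B$ for a dimensional constant $C_1$. Set
$$Z=\hat\Lambda\Gamma(C_1B).$$
This ellipsoid is a function of $(V,S)$ and takes countably many values. Moreover $X\in\Sigma\subset Z$ and $|Z|\le e^{CS}|\Sigma|$. With (4.5), this proves the second bound in (4.1).

We claim that, given $V'$ and $S$, there are at most $CS^n$ possible values of $Z$. The diagonal entries in (4.8) show that each $\Lambda_i$ is within a factor $2^S$ of $g'_{ii}$. So there are at most $(2S+2)^n$ possibilities for $\hat\Lambda$.

Suppose $g=\nu\Lambda$ and $\tilde g=\tilde\nu\tilde\Lambda$ both satisfy (4.8) and give the same $\hat\Lambda$. Then $\|g^{-1}\tilde g\|\le4^S$, and
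$$\omega^{-1}\Gamma^{-1}\tilde\Gamma\tilde\omega=\hat\Lambda^{-1}\Lambda\,(g^{-1}\tilde g)\,\tilde\Lambda^{-1}\hat\Lambda .$$
For $i>j$, the $(i,j)$ entry of this unipotent matrix has modulus at most
$$4^{-iS}\cdot4^S\cdot2\cdot4^{jS}\le2.$$
Thus the integer matrix $\Gamma^{-1}\tilde\Gamma$ has bounded entries. There are therefore $O(1)$ possibilities for $\Gamma$, which proves the claim.

**Step 6: the information bounds.** By Step 5 and Jensen's inequality,
$$H(Z|V)\le H(S)\le C\log(1+R),$$
$$H(Z|V')\le H(S)+\mathbb E\log(CS^n)\le C\log(1+R).$$
Now (E3) and (4.3) give $H(Z)\le CR$. Also, by (4.3),
$$I(\pi;Z|X)\le I(\pi;V|X)+H(Z|V)=H(Z|V),$$
$$I(X;Z|P)\le I(X;V'|P)+H(Z|V')=H(Z|V').$$
This proves (4.2). ∎

## 5. From local estimates to sharp global estimates

For an admissible pair with $X\in B$, put
$$D=\log|B|-h(X,\pi)\ge0.$$
Each term on the right of (2.1) is bounded above by a constant. Also $h(\pi)\le0$ and $h(X,\pi)\le h(X)\le\log|B|$. It follows that
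$$h(X),\ h(\pi),\ h(P|\pi),\ h(X|P)\in[-D-C,\ C],\qquad I\le D.\tag{5.1}$$

**Proposition 5.1.** *Let $\beta\ge0$. Suppose that for every $\varepsilon>0$,*
$$\Delta\le\beta I+\varepsilon D+C_\varepsilon\tag{5.2}$$
*for all admissible pairs with $X\in B$. Then $\mathrm{DC}_\beta(n,k)$ holds.*

*Proof.* Let $0<\varepsilon<1$. If $X\in B$, then
$$D=\log|B|-(k+1)h(X)+nh(X|P)+I-\Delta\le(k+1)\big(\log|B|-h(X)\big)+I-\Delta+C.$$
Insert this in (5.2). By Lemma 2.2, whenever $X$ lies in an ellipsoid $\mathcal E$,
$$(1+\varepsilon)\Delta\le(\beta+\varepsilon)I+\varepsilon(k+1)\big(\log|\mathcal E|-h(X)\big)+C_\varepsilon .\tag{5.3}$$

Now take any admissible pair, and let $Z$ be given by Proposition 4.1. Apply (5.3) conditionally on each value of $Z$ and average. The averages converge absolutely, because $H(Z)<\infty$ and the conditional laws have a common compact support.

Since $I(\pi;Z)\le I(X;Z)+I(\pi;Z|X)$ and $k\ge1$, the average of the conditional values of $\Delta$ is
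$$\Delta-nI(X;Z|P)-I(\pi;Z)+kI(X;Z)\ \ge\ \Delta-C\log(1+R).$$
The average of the conditional values of $I$ is
$$I(X;\pi|Z)\le I+I(\pi;Z|X)\le I+C\log(1+R).$$
Finally,
$$\mathbb E\log|Z|-h(X|Z)\le\mathbb E\log|Z|-h(X)+H(Z)\le CR.$$
Using $\log(1+R)\le\varepsilon R+C_\varepsilon$, we obtain
$$(1+\varepsilon)\Delta\le(\beta+\varepsilon)I+C\varepsilon R+C_\varepsilon .$$

If $\Delta\ge0$, then $R\le I+C_0$, and so
$$\Delta\le(\beta+C\varepsilon)I+C_\varepsilon.$$
If $\Delta<0$, this bound is trivial. Since $C$ does not depend on $\varepsilon$, (2.3) holds for every $\beta'>\beta$. ∎

**Proof of Theorem 3(1).** Apply Lemma 2.1 with $\Omega=B$ to a triple whose reciprocals are within $\eta$ of $(1/p_\beta,1/q_\beta,1/r_\beta)$. By (5.1),
$$\Delta-\beta I\le C\eta D+C_\eta.$$
Since $\eta$ is arbitrary, this is (5.2). ∎

## 6. From lines to planes

**Proof of Theorem 3(2).** We verify (5.2). Let $(X,\pi)$ be admissible with $X\in B$.

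Given $(X,\pi)$, choose a one-dimensional subspace $\theta\subset\pi$ uniformly at random. Then $(X,\theta)$ is an admissible pair for lines. Put
$$L=X+\theta,\qquad A=h(X|L).$$
Let $\bar X,\bar\pi,\bar P$ be the projections of $X,\pi,P$ onto $\theta^\perp$. Given $\theta$, the pair $(\bar X,\bar\pi)$ is admissible with parameters $(n-1,k-1)$. The average over $\theta$ of its quantity $\Delta$ is
$$\bar\Delta=(n-1)h(\bar X|\bar P,\theta)+h(\bar\pi|\theta)-(k-1)h(\bar X|\theta).$$
We have $I(\bar X;\bar\pi|\theta)\le I(X;\pi,\theta)=I\le D$. So the hypothesis $\mathrm{DC}_\beta(n-1,k-1)$ gives
$$\bar\Delta\le\beta I+\varepsilon D+C_\varepsilon.\tag{6.1}$$
It remains to show that $\Delta\le\bar\Delta+C\log(2+D)$.

*The chain rule.* The invariant probability measure on flags $\theta\subset\pi$ can be disintegrated in either order. This and the chain rule give
$$h(\bar\pi|\theta)=h(\pi)-h(\theta),\qquad h(\bar X|\theta)=h(X|\theta)-A,$$
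$$h(X|P)=h(\bar X|\bar P,\theta)+h(X|L,\pi)\le h(\bar X|\bar P,\theta)+A.\tag{6.2}$$
Because $k\ge2$, we also have
$$h(\theta)+(k-1)h(X|\theta)\le(k-1)h(X)+h(\theta|X).$$
Substituting these relations in the definition of $\bar\Delta$ gives
$$\Delta-\bar\Delta\le h(X|P)+dA+h(\theta|X)-h(X).\tag{6.3}$$

*A second point on the line.* Let $X'$ be a conditionally independent copy of $X$ given $L$, and let $\ell=\mathbb E\log|X-X'|$. The bound $U\ge-C$ of Lemma 3.2, applied to $(X,\theta)$, gives the first inequality below. Polar coordinates centred at $X$ give the second:
$$A\le\ell+C,\qquad h(\theta|X)+A+(n-1)\ell\le h(X'|X)+C.\tag{6.4}$$
Use the first inequality $d-1$ times and the second once in (6.3). This gives
$$\Delta-\bar\Delta\le h(X|P)-k\ell-I(X;X')+C.\tag{6.5}$$

*The information shared by the two points.* Let $j=\lceil\log_2|X-X'|\rceil\le1$. By (6.4), (6.2) and (5.1),
$$\ell\ge A-C\ge h(X|P)-C\ge-D-C.$$
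So (E2), applied to $2-j$, gives $H(j)\le C\log(2+D)$.

Let $Q$ be the dyadic cube of side $2^j$ containing $X$. Then $H(Q|X)\le H(j)$ and $H(Q|X')\le H(j)+C$. By (E3),
$$H(Q)\le I(X;X')+C\log(2+D).$$
A $k$-plane meets $Q$ in measure at most $C2^{jk}$. Hence
$$h(X|P)\le h(X|P,Q)+H(Q)\le k\ell+I(X;X')+C\log(2+D).$$

With (6.5), this gives $\Delta\le\bar\Delta+C\log(2+D)$. Now (6.1) yields (5.2), and Proposition 5.1 completes the proof. ∎

**Proof of Theorem 1.** By Theorem 3(2), it suffices to show that $\mathrm K(n)$ implies $\mathrm{DC}_0(n,1)$.

Fix a smooth $\varphi\ge0$ supported in $B$ with integral $1$. Put $\varphi_j=2^{jn}\varphi(2^j\cdot)$ and $\psi_j=\varphi_j-\varphi_{j-1}$. If $f$ is supported in $B$, then
$$\sup_y|T_{n,1}(f*\varphi_j)(\theta,y)|\le Cf^*_{2^{-j}}(\theta).$$
So $\mathrm K(n)$ gives, for $j\ge1$,
$$\|T_{n,1}(f*\psi_j)\|_{L^n(L^\infty)}\le C_\varepsilon2^{\varepsilon j}\|f\|_n.\tag{6.6}$$

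Plancherel's theorem gives $\|T_{n,1}u\|_{L^2(L^2)}^2=c\int|\hat u(\xi)|^2|\xi|^{-1}d\xi$. Since $|\hat\psi_j(\xi)|^2\le C2^{-j}|\xi|$,
$$\|T_{n,1}(f*\psi_j)\|_{L^2(L^2)}\le C2^{-j/2}\|f\|_2.\tag{6.7}$$

Interpolate these mixed-norm bounds [BP], with a small weight $\eta$ on (6.7) and with $\varepsilon<\eta/2$. The resulting bounds are summable in $j$. The remaining term $f*\varphi_0$ is supported in $2B$ and bounded by $C\|f\|_1$.

So (1.1) holds for functions supported in $B$, at exponents whose reciprocals tend to $(1/n,1/n,0)$ as $\eta\to0$. Theorem 3(1) now gives $\mathrm{DC}_0(n,1)$. ∎

**Proof of Theorem 3(3).** For $m\ge6$, R. Oberlin [Ob2, Theorem 1.1] proved the X-ray estimate in $\mathbb R^m$, for functions supported in a ball, at
$$(p,q,r)=\Big(\frac{4m+3}7,\ \frac{4m+3}4-\varepsilon,\ \frac{4m+3}3-\varepsilon\Big).$$
These triples converge to the one with $\beta=3/4$. Take $m=n-k+1$ and apply parts 1 and 2.

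In $\mathbb R^3$, Wolff [Wo] proved the local estimate at $(5/2,10/3,10)$, which is $\beta=1/3$, with a loss of $\varepsilon$ derivatives. This is the analogue of (6.6) at those exponents. Interpolate with (6.7) as above and apply part 1. ∎

## 7. Proof of Corollary 4

**Part 1.** Let $n=d+1$ and $k=1$. The triple $(p',a',b')$ satisfies (1.2). The adjoint of $f_0\mapsto\rho$ is $u\mapsto\int u(t,x+tv)\,dt$. On $|v|\le1$, this operator and its mixed norms are comparable to those of $T_{n,1}$.

Theorem 1 therefore gives the estimate for $f_0$ supported in $|v|\le1$. Since $a'=dp$, the estimate is invariant under dilations in $v$. The general case follows by monotone convergence.

**Part 2.** By Hölder's inequality,
$$\mathcal M_\delta f(\pi)\le C\delta^{-d/r}\|T|f|(\pi,\cdot)\|_r.$$
Apply Theorem 1 with $d/r=n/p-k$.

**Part 3.** With $\varphi_j,\psi_j$ as above, put $f_j=f*\psi_j*(\varphi_j+\varphi_{j-1})$. Then $f=f*\varphi_0*\varphi_0+\sum_{j\ge1}f_j$. Hölder's inequality in $y$ gives
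$$\mathcal Nf_j(\pi)\le C2^{jd/r}\|T(f*\psi_j)(\pi,\cdot)\|_r.\tag{7.1}$$
By Theorem 1, for every $\beta>0$,
$$\|\mathcal Nf_j\|_{q_\beta}\le C_\beta2^{jd/r_\beta}\|f\|_{p_\beta}.\tag{7.2}$$

Next, we have
$$T_{n,k}u(\theta\oplus\bar\pi,\cdot)=T_{n-1,k-1}[T_{n,1}u(\theta,\cdot)](\bar\pi,\cdot).$$
Apply Theorem 1 for $(n-1,k-1)$, where all the exponents $p$ are less than $n$. For $u$ supported in $2B$ and any $1\le r<\infty$, this and Hölder's inequality give
$$\|T_{n,k}u\|_{L^1(L^r)}\le C_r\|T_{n,1}u\|_{L^n(L^n)}.$$
For $u=f*\psi_j$, the right side is at most $C_r2^{-j/n}\|f\|_n$, by interpolation between (6.7) and the trivial $L^\infty$ bound. Taking $r=2nd$ in (7.1), we get
$$\|\mathcal Nf_j\|_1\le C2^{-j/(2n)}\|f\|_n.\tag{7.3}$$

Interpolate (7.2) and (7.3), with a small weight on (7.3). Then choose $\beta$ small enough that the bounds are summable in $j$. This bounds $\mathcal N$ from $L^{p_1}(B)$ to $L^{q_1}(G)$ with $(p_1,q_1)$ arbitrarily close to $(n/k,n)$. Interpolation with the trivial bound $L^\infty(B)\to L^\infty(G)$ gives all $p>n/k$ and $q<kp$. ∎

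## 8. Finite fields: proof of Theorem 5

Use counting measure on points and on the cosets of each subspace, and the uniform probability measure on Grassmannians. Thus $h(X)=H(X)$ and $h(\pi)=H(\pi)-\log|G|$.

The proof of Lemma 2.1 applies unchanged. With $(p,q,r)=(n/k,n,\infty)$, it shows that Theorem 5 is equivalent to $\Delta\le C_n$ for all random pairs $(X,\pi)$. The case $k=1$ is the Kakeya maximal theorem of [EOT]. We induct on $k$ with $n-k$ fixed.

Define $\theta,L,A,X'$ and $\bar\Delta$ as in Section 6, with $\mathbb F^n/\theta$ in place of $\theta^\perp$. By induction, $\bar\Delta\le C$. The derivation of (6.3) is unchanged. Now set
$$\ell=\mathbb P(X\ne X')\log|\mathbb F|.$$

We check (6.4). First, $A=H(X|L,X')\le\log2+\ell$. Second, let $N_1\ge|\mathbb F|^{n-1}$ be the number of directions of lines. Two distinct points determine $\theta$, so
$$H(\theta|X)+A=H(\theta,X'|X)\le H(X'|X)+\mathbb P(X=X')\log N_1 .$$
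Subtracting $\log N_1$ gives $h(\theta|X)+A+(n-1)\ell\le H(X'|X)$. Thus (6.4) holds, and hence so does (6.5).

Let $Q=X$ if $X=X'$, and let $Q$ be a fixed extra symbol otherwise. Both $H(Q|X)$ and $H(Q|X')$ are at most $\log2$. By (E3),
$$H(X|P)\le H(X|P,Q)+H(Q)\le k\ell+I(X;X')+2\log2 .$$
So (6.5) gives $\Delta\le\bar\Delta+C$, with $C$ independent of $\mathbb F$. ∎

## 9. The torus: proof of Theorem 6

By Hölder's inequality on $\mathbb T^d$, we may take $b=dp/(d+1)$. We precompose $f_0\mapsto\rho$ with the projection onto functions of mean zero in $x$, which is bounded on every space used below.

**Bounded velocities.** Suppose first that $f_0$ is supported in $|v|\le2$. Write $f_0=\sum_{m\ne0}F_m(v)e^{im\cdot x}$. Plancherel's theorem in $t$ and the Cauchy–Schwarz inequality on hyperplanes orthogonal to $m$ give
$$\int_{\mathbb R}\Big|\int F_m(v)e^{-itm\cdot v}dv\Big|^2dt\le C|m|^{-1}\|F_m\|_2^2 .$$
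So $f_0\mapsto\rho$ maps $L^2_vH^s_x$ to $L^2_tH_x^{s+1/2}$. Sobolev embedding, with $s=0$ and $s=-1/2$, gives the bounds
$$L^2_vL^2_x\to L^2_tL_x^{2d/(d-1)},\qquad L^2_vL_x^{2d/(d+1)}\to L^2_tL^2_x .$$
Minkowski's inequality gives $L^1_vL^c_x\to L^\infty_tL^c_x$ for $1\le c\le\infty$. By interpolation,
$$\|\rho\|_{L^q_tL^r_x}\le C\|f_0\|_{L^{q'}_vL^c_x},\qquad \frac dc=\frac1q+\frac dr,$$
whenever $(1/q,1/r)$ is interior to the quadrilateral with vertices
$$(0,0),\quad(0,1),\quad\big(\tfrac12,\tfrac12\big),\quad\big(\tfrac12,\tfrac{d-1}{2d}\big).$$

The point $(1/p,1/p)$ is interior. For small $\eta>0$ we may therefore take
$$\frac1{q_\pm}=\frac1p\pm\eta,\qquad\frac1{r_\pm}=\frac1p\mp\frac\eta d,\qquad c=b.$$
Since $p'<a$, we may also assume $q_\pm'\le a$. Hölder's inequality in $v$ then gives the bounds $L^a_vL^b_x\to L^{q_\pm}_tL^{r_\pm}_x$.

**Summation over velocity scales.** For general $f_0$, let $\rho_j$ be the density generated by the part of $f_0$ where $2^j\le|v|<2^{j+1}$. Let $c_j$ be the $L^a_vL^b_x$ norm of $|v|^\gamma f_0$ on that region. Rescaling $v$ and $t$ gives
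$$\|\rho_j\|_{L^{q_\pm}_tL^{r_\pm}_x}\le C2^{\mp\eta j}c_j.$$
By Hölder's inequality,
$$\|\rho_j\rho_l\|_{L^{p/2}_{t,x}}\le C2^{-\eta|j-l|}c_jc_l .\tag{9.1}$$
In particular $\|\rho_j\|_p\le Cc_j$.

Fix an integer $M\ge p$, so that $|\rho|^p\le(\sum_j|\rho_j|^{p/M})^M$. Expand the power and apply Hölder's inequality to each term, using (9.1) on the factors with the largest and smallest indices. This gives
$$\|\rho\|_p^p\le C\sum_{j_1\le\dots\le j_M}2^{-\eta p(j_M-j_1)/M}\prod_{i=1}^Mc_{j_i}^{p/M}\le C\sum_jc_j^p ,$$
where the last step uses the arithmetic–geometric mean inequality. Since $a\le p$,
$$\Big(\sum_jc_j^p\Big)^{1/p}\le\Big(\sum_jc_j^a\Big)^{1/a}=\||v|^\gamma f_0\|_{L^a_vL^b_x}.\qquad∎$$
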